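\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}

\newcommand{\sO}{\mathscr{O}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathbb O}
\newcommand{\dP}{\check{\PP}}
\newcommand{\bH}{\mathbf{H}}
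\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\ts}{\otimes}
\newcommand{\om}{\omega}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Db}{D^b}
\DeclareMathOperator{\Dqc}{D_{qc}}
\DeclareMathOperator{\Perf}{Perf}

\begin{document}

\title{Homological projective duality for the Cayley plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Cayley plane $\OO\PP^2$, with the Lefschetz collection of Faenzi and Manivel, is homologically projectively dual to a noncommutative resolution of the Cartan cubic, as conjectured by Belmans, Kuznetsov and Smirnov. The resolution is the endomorphism algebra of the cokernel of the Hessian matrix of the cubic, and its derived category has a full strongly exceptional collection of length $54$. This describes the derived categories of all linear sections of $\OO\PP^2$, and proves a conjecture of Iliev and Manivel on cubic sevenfolds.
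\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{The Cayley plane}
Let $V=V_{\om_1}$ be a $27$-dimensional irreducible representation of the simply connected complex group $E_6$, and let $X=\OO\PP^2\subset\PP V$ be the variety of highest weight lines. It has dimension $16$ and canonical bundle $\sO_X(-12)$. We write $\cE_\om$ for the irreducible homogeneous bundle with highest weight $\om$, so that $\cE_{\om_1}=\sO_X(1)$. Put $\cS_a=\cE_{a\om_6}$ and $\cS=\cS_1$. The bundles $\cS$ and $\cS_2$ have ranks $10$ and $54$. We have $\cS_a^*\cong\cS_a(-a)$ and $H^0(\cS)=V$.

Completing \cite{Man}, Faenzi and Manivel \cite{FM} proved that
\begin{equation}\label{FM}
\Db(X)=\langle\cA_0,\cA_1(1),\ldots,\cA_{11}(11)\rangle,\qquad
\cA_t=\begin{cases}\langle\cS_2^*,\cS^*,\sO_X\rangle,&0\le t\le2,\\
\langle\cS^*,\sO_X\rangle,&3\le t\le11,\end{cases}
\end{equation}
the $27$ bundles forming a strongly exceptional collection. Full exceptional collections are now known on all rational homogeneous spaces \cite{SvdK}. But \eqref{FM} is also a Lefschetz decomposition, so it has a homological projective dual. The purpose of this paper is to find that dual, and in this way to extend \eqref{FM} from $X$ to all its linear sections.

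\subsection*{The Cartan cubic and its Hessian}
Identify $V^*$ with the space of Hermitian $3\times3$ matrices over the complexified octonions. Their determinant $c$ is $E_6$-invariant. It defines the Cartan cubic $Y\subset\dP=\PP V^*$, which is the projective dual variety of $X$. The singular locus of $Y$ is the dual Cayley plane $\check X$, of codimension $10$ in $\dP$. The orbits of $E_6$ in $\dP$ are $\dP\setminus Y$, $Y\setminus\check X$ and $\check X$. They are represented by the diagonal matrices of rank $3$, $2$ and $1$. We refer to \cite{IM} for these facts.

The second derivatives of $c$ form a symmetric matrix of linear forms
\[
h:V^*\ts\sO_{\dP}(-1)\to V\ts\sO_{\dP}.
\]
At $y=\mathrm{diag}(\xi_1,\xi_2,\xi_3)$ it is the direct sum
\begin{equation}\label{hessian}
h_y=\begin{pmatrix}0&\xi_3&\xi_2\\ \xi_3&0&\xi_1\\ \xi_2&\xi_1&0\end{pmatrix}\oplus\xi_1\nu\oplus\xi_2\nu\oplus\xi_3\nu,
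\end{equation}
where $\nu$ is a nondegenerate form in $8$ variables. Thus $h$ has rank $27$, $18$ and $10$ on the three orbits. We denote by $\cN$ the image and by $\cM$ the cokernel of $h_{|Y}$:
\[
0\to\cN\to V\ts\sO_Y\to\cM\to0.
\]
These sheaves have ranks $18$ and $9$. Their restrictions to cubic sevenfolds were studied in \cite{IM}.

\subsection*{Homological projective duality}
Let $\iota:\cX\hookrightarrow X\times\dP$ be the universal hyperplane section, a smooth divisor of bidegree $(1,1)$. Kuznetsov \cite{Kuz} attaches to \eqref{FM} the category
\[
\sC=\{F\in\Db(\cX)\mid\iota_*F\in\cA_0\boxtimes\Db(\dP)\}.
\]
A variety over $\dP$, possibly equipped with a sheaf of algebras, is \emph{homologically projectively dual} to $X$ if its derived category is $\dP$-linearly equivalent to $\sC$.

The dual was known for the other three Severi varieties \cite{KuzQ,KuzG,BBF}. For the Cayley plane, Belmans, Kuznetsov and Smirnov showed that $\sC$ is supported over $Y$, and conjectured that it is a noncommutative resolution of $Y$ \cite[Conjecture~1.2]{BKS}. Earlier, Iliev and Manivel \cite{IM} had conjectured that the Calabi--Yau category of a general cubic sevenfold, written as a linear section of $Y$, also occurs in the orthogonal section of $X$. We prove both conjectures.

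\subsection*{The main result}
We write $\Db(Y,\cR)$ for the bounded derived category of coherent right modules over a sheaf of algebras $\cR$.

\begin{thm*}
Let $\cR$ be either $\sEnd(\cM)$ or $\sEnd(\cN)$.
\begin{enumerate}[i)]
\item The algebra $\cR$ has finite homological dimension, so it is a noncommutative resolution of the Cartan cubic.
\item The pair $(Y,\cR)$ is homologically projectively dual to the Cayley plane. This holds for \eqref{FM}, and also for the variant used in \cite{BKS}, whose first block is $\cA_0^*=\langle\sO_X,\cS,\cS_2\rangle$.
\item Take $\cR=\sEnd(\cN)$, and put $\cN_1=\cN$, $\cN_2=\sO_Y$. There is an arithmetically Cohen--Macaulay sheaf $\cN_0$ of rank $126$ on $Y$ such that the $\cR$-modules $\cP_j=\sHom(\cN,\cN_j)$ are locally projective and the Lefschetz decomposition dual to \eqref{FM} is
\[
\Db(Y,\cR)=\langle\cB_{23}(-23),\ldots,\cB_1(-1),\cB_0\rangle,\quad
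\cB_k=\begin{cases}\langle\cP_0,\cP_1,\cP_2\rangle,&0\le k\le14,\\
\langle\cP_2\rangle,&15\le k\le23.\end{cases}
\]
These $54$ modules form a full strongly exceptional collection.
\end{enumerate}
\end{thm*}

Let $L\subset V^*$ be any subspace, of dimension $r$. Let $X_L=X\cap\PP L^\perp$, and let $\cR_L$ be the restriction of $\sEnd(\cN)$ to $\PP L$. Both are taken in the derived sense, which for general $L$ is the usual one.

\begin{corol}\label{sections}
There are semiorthogonal decompositions with the same component $\sC_L$:
\begin{align*}
\Perf(X_L)&=\langle\sC_L,\cA_r(1),\ldots,\cA_{11}(12-r)\rangle,\\
\Perf(\PP L,\cR_L)&=\langle\cB_{23}(3-r),\ldots,\cB_{27-r}(-1),\sC_L\rangle.
\end{align*}
Suppose that $r\ge2$ and that $Y_L=Y\cap\PP L$ is a smooth cubic hypersurface of $\PP L$. Then $r\le10$, the variety $X_L$ is smooth of dimension $16-r$, and
\[
\sC_L\cong\Db(Y_L)\quad(r\le3),\qquad
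\sC_L\cong\langle\sO_{Y_L},\ldots,\sO_{Y_L}(r-4)\rangle^\perp\quad(r\ge4).
\]
\end{corol}

The case $r=0$ is \eqref{FM}, and the case of a smooth hyperplane section is the main result of \cite{BKS}. Both are used in our proof. Here are some of the new cases, with $Y_L$ smooth when $r\le10$.
\begin{itemize}
\item For $r=9$, the orthogonal of six exceptional bundles on the Fano sevenfold $X_L$ is equivalent to the three-dimensional Calabi--Yau category of the cubic sevenfold $Y_L$. This is the conjecture of Iliev and Manivel.
\item For $r=6$, the tenfold $X_L$ carries the K3 category of the cubic fourfold $Y_L$. A general cubic of dimension at most seven is of the form $Y_L$, by \cite[Proposition~3.1]{IM}.
\item For $r=2$ and $r=4$, the variety $X_L$ has a full exceptional collection of length $24$.
\item For $r=12$ and $L$ general, $X_L$ is a Calabi--Yau fourfold. Its derived category is the complement of nine exceptional objects in a noncommutative resolution of a cubic tenfold singular along a curve.
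\end{itemize}

The proof rests on an inequality between two numbers. In Section~\ref{s1} we bound the degrees that occur when certain bundles are expanded in the collection \eqref{FM}. In Section~\ref{s2} we deduce that the relative morphisms between three natural objects of $\sC$ are computed by complexes of vector bundles on $\dP$ of length at most $7$. In Section~\ref{s3} we determine these complexes outside $\check X$. As $\check X$ has codimension $10$, this determines them everywhere, and Section~\ref{s4} concludes. Extending an identification of algebras from the smooth locus by a depth estimate is in the spirit of the work of Rennemo and Segal on Pfaffians \cite{RS}.

\section{Expanding bundles in the exceptional collection}\label{s1}

Pullbacks, pushforwards and duals of objects of derived categories are derived, and $\Hom^\bullet$ is the graded space of all Ext groups. Set $\ell_0=\ell_1=12$, $\ell_2=3$, and
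\[
S_{i,t}=\cS_i^*(t)[i-2t]\qquad(0\le i\le2,\ t\in\ZZ).
\]
Note that $S_{i,t-1}=S_{i,t}(-1)[2]$. Up to shifts, the collection \eqref{FM} consists of the $S_{i,t}$ indexed by $I=\{(i,t)\mid0\le t<\ell_i\}$. Every $Z\in\Db(X)$ therefore has a canonical filtration with factors $Z^{i,t}\ts S_{i,t}$, in which the later members of the collection give the subobjects. We call the graded vector spaces $Z^{i,t}$ the \emph{coefficients} of $Z$, and set $Z^{i,t}=0$ for $(i,t)\notin I$.

\begin{lem}\label{bott}
\begin{enumerate}[i)]
\item For $0\le a,b\le2$, multiplication $H^0(\cS_a)\ts H^0(\cS_b)\to H^\bullet(\cS_a\ts\cS_b)$ is an isomorphism.
\item The bundle $\cS_2(-1)$ is acyclic. We have $\Hom^\bullet(\cS_2^*,\cS^*)=\Hom^\bullet(\cS^*,\cS_2(-1))=V$, and composition $V\ts V\to\Hom^\bullet(\cS_2^*,\cS_2(-1))$ is an isomorphism.
\end{enumerate}
\end{lem}

\begin{proof}
Decomposing products of harmonic polynomials for $\mathrm{Spin}_{10}$ gives
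\[
\cS_a\ts\cS_b=\bigoplus_{0\le l\le k\le\min(a,b)}\cE_{(a+b-2k)\om_6+(k-l)\om_5+l\om_1}.
\]
By Bott's theorem the summands have no higher cohomology, and their spaces of sections are distinct irreducible representations. The image of the multiplication generates the bundle, so it contains all these representations. By Weyl's formula the dimensions agree:
\begin{gather*}
27^2=351+351+27,\qquad 27\cdot351=3003+5824+650,\\
351^2=19305+54054+7722+34398+7371+351.
\end{gather*}
This proves i).

After a twist by $\sO_X(-1)$ the summands with $l=0$ become acyclic. Hence $\cS_b(-1)$ is acyclic, and $H^\bullet(\cS_a\ts\cS_b(-1))\cong H^\bullet(\cS_{a-1}\ts\cS_{b-1})$ for $a,b\ge1$. In view of i), it remains to see that the bundle map $\cS\ts\cS\to\sHom(\cS_2^*,\cS_2(-1))$ inducing the composition is injective. On a fibre, it sends a $10\times10$ matrix $A$ to the operator taking a traceless symmetric matrix $B$ to the traceless part of $AB+BA^T$. This map is nonzero on scalar, on skew and on traceless symmetric matrices $A$, so it is injective.
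\end{proof}

Put $\cK_0=\sO_X$ and $\cK_1=(V^*\ts\sO_X)/\cS^*$. The two sequences below are the halves of the six-term sequence of \cite[Lemma~2]{FM}. We need their common term to be exceptional, and we derive them from \eqref{FM}. (In particular this term does not split, although a splitting is asserted in the proof in the first arXiv version of \cite{FM}.)

\begin{lem}\label{six}
There are a homogeneous bundle $\cK_2$, a representation $W$ of dimension $378$, and equivariant exact sequences
\begin{gather}
0\to\cS_2^*\to V^*\ts\cS^*\to W\ts\sO_X\to\cK_2\to0,\label{left}\\
0\to\cK_2\to W^*\ts\sO_X(1)\to V\ts\cS^*(2)\to\cS_2^*(3)\to0.\label{right}
\end{gather}
Moreover, $\Hom^\bullet(\cK_j,S_{i,0})$ is $\CC$ for $i=j$ and $0$ otherwise.
\end{lem}

\begin{proof}
The coevaluation $\cS_2^*\to V^*\ts\cS^*$ is a nonzero equivariant map from an irreducible bundle. It is therefore injective, with locally free cokernel $\cQ$. The space $\Hom^\bullet(\cQ,\sO_X)$ is the kernel $W^*$ of the surjection $V\ts V\to H^0(\cS_2)$. Let $\cK_2$ be the cone of $\cQ\to W\ts\sO_X$. Then $(\cK_0,\cK_1,\cK_2)$ is the exceptional collection obtained by mutating $(\cS_2^*,\cS^*,\sO_X)$ into its dual, which gives the last assertion. The object $\cK_2$ has rank $162$ and generates the left orthogonal of $\cA_3$ in $\cA_0$.

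For every $A\in\cA_0$ we have $\Hom^\bullet(A,\sO_X(-1))=0$ by \eqref{FM}, and
\[
\Hom^\bullet(A,\cS_b)\cong\Hom^\bullet(A,\sO_X)\ts H^0(\cS_b),\qquad
\Hom^\bullet(A,\cS_2(-1))\cong\Hom^\bullet(A,\cS^*)\ts V,
\]
because the natural maps are bijective on the three generators, by Lemma~\ref{bott}. So $\cK_2$ is left orthogonal to $\cS_b$ and $\cS_b(-1)$ for $b=0,1,2$. Equivalently, $\cK'=\cK_2^*(1)$ is right orthogonal to $\cA_1(1)$ and $\cA_2(2)$.

Now $\cK'$ is a complex with terms $W^*\ts\sO_X(1)$, $V\ts\cS^*(2)$ and $\cS_2^*(3)$. Twisting \eqref{FM} by $\sO_X(1)$, we see that they are right orthogonal to $\cA_t(t)$ for $t\ge3$. Hence $\cK'\in\cA_0$. The same terms are left orthogonal to $\cA_3$; for the last one, use
\[
\Hom^\bullet(\cS_2^*(3),\cS_j^*)=\Hom^\bullet(\cS_j^*(j+1),\cS_2^*)=0\qquad(j=0,1).
\]
Since $\cK'$ is exceptional, $\cK'\cong\cK_2[n]$ for some $n$, which is even because the ranks agree. The cohomology of $\cK_2$ lies in degrees $-1,0$ and is nonzero in degree $0$, while that of $\cK'$ lies in degrees $0,1$. So $n=0$, both objects are sheaves, and the two sequences follow.
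\end{proof}

Thus $A^{i,0}=\Hom^\bullet(\cK_i,A)$ for $A\in\cA_0$. The coefficients of each $\cK_j$ lie in degree $0$. Those of $\cK_2$ are $W$, $V^*$, $\CC$ for $i=0,1,2$.

\begin{lem}\label{positive}
Suppose that $u>t$, or that $(i,t)$ and $(j,u)$ are distinct elements of $I$. Then $\Hom(S_{i,t},S_{j,u}[n])=0$ for all $n\le0$.
\end{lem}

\begin{proof}
This group is $\Ext^e(\cS_i^*,\cS_j^*(u-t))$ with $e=n+j-i-2(u-t)$. For $u>t$ we have $e<0$, unless $n=0$, $i=0$, $j=2$ and $u=t+1$. In that case the group is $H^0(\cS_2(-1))=0$. For $u=t$ and $j<i$ we have $e<0$ again. The other cases follow from semiorthogonality.
\end{proof}

The next lemma is a standard property of collections with this vanishing.

\begin{lem}\label{extreme}
Let $Z\ne0$, and let $d$ and $e$ be the lowest and highest degrees occurring in its coefficients. Then $\Hom(Z,S_a[-e])\ne0$ for some $a\in I$, and $\Hom(S_b,Z[d])\ne0$ for some $b\in I$.
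\end{lem}

\begin{proof}
Let $a$ be the first index such that $Z^a$ is nonzero in degree $e$. Consider the triangle $Z'\to Z\to Z''$, where $Z''$ collects the factors preceding $a$. There is a nonzero map $Z'\to S_a[-e]$. The obstruction to extending it to $Z$ lies in $\Hom(Z'',S_a[1-e])$. This group vanishes by Lemma~\ref{positive}, since $Z''$ is an iterated extension of objects $S_{a'}[-e']$ with $a'\ne a$ and $e'\le e-1$. The second assertion is dual, with $b$ the last index at which the degree $d$ occurs.
\end{proof}

\begin{prop}\label{seven}
The coefficients of $Z_j=\cK_j(-1)[1]$ lie in degrees $-7,\ldots,0$. The nonzero coefficients of $Z_2$ are
\[
Z_2^{0,0}=W^*[1],\qquad Z_2^{1,1}=V[1],\qquad Z_2^{2,2}=\CC[1].
\]
\end{prop}

\begin{proof}
The coefficients of $Z_2$ are read off from \eqref{right}. In general, $Z_j$ is an iterated extension of objects $S_{l,-1}[-1]$. By Lemma~\ref{positive}, $\Hom(Z_j,S_{i,t}[-e])=0$ for $(i,t)\in I$ and $e\ge1$. Lemma~\ref{extreme} gives the upper bound.

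For the lower bound, let $(i,t)\in I$ and consider
\[
\Hom(S_{i,t},Z_j[d])=\Hom(S_{i,t+1},\cK_j[d-1]).
\]
Since $\cK_j\in\cA_0$, this vanishes unless $t+1=\ell_i$. For $i=0,1$ we have $S_{i,12}=S_{i,0}(12)[-24]$. By Serre duality the group is then dual to $\Hom(\cK_j,S_{i,0}[-7-d])$, which vanishes unless $d=-7$. For $i=2$, the sequence \eqref{right} gives a map $S_{2,3}\to\cK_2[-2]$ whose cone is left orthogonal to $\cA_0$. The group is then $\Hom(\cK_2,\cK_j[d+1])$, which vanishes unless $d=-1$. We conclude by Lemma~\ref{extreme}.
\end{proof}

\section{Three objects on the universal hyperplane section}\label{s2}

Let $p:\cX\to X$ and $\pi:\cX\to\dP$ be the projections. For objects $F,F'$ on $\cX$ we write
\[
\bH(F,F')=\mathbf R\pi_*\mathbf R\sHom(F,F').
\]
Over an affine open subset of $\dP$, sections of $\cH^n\bH(F,F')$ are morphisms $F\to F'[n]$.

Let $\sD\subset\Db(X\times\dP)$ be generated by the $\cA_t(t)\boxtimes\Db(\dP)$ with $t\ge1$. Every object $K$ on $X\times\dP$ fits into a functorial triangle
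\[
\delta K\to K\to\alpha K,\qquad\delta K\in\sD,\quad\alpha K\in\cA_0\boxtimes\Db(\dP).
\]
By adjunction, $\sC$ is the right orthogonal of $\iota^*\sD$. The subcategory generated by $\iota^*\sD$ is admissible \cite[\S5]{Kuz}, so the inclusion of $\sC$ has a $\dP$-linear left adjoint $\gamma$. We define
\[
G_j=\gamma(p^*\cK_j),\qquad\cR_{ij}=\bH(G_i,G_j)\qquad(0\le i,j\le2).
\]
For $F\in\sC$ we have $\bH(G_i,F)=\bH(p^*\cK_i,F)$. By Lemma~\ref{six}, it follows that
\begin{equation}\label{factors}
\iota_*F\ \text{has a filtration with factors}\ S_{i,0}\boxtimes\bH(G_i,F),\quad i=0,1,2.
\end{equation}
This remains true over open subsets of $\dP$, and for unbounded quasi-coherent complexes.

The functors $\alpha$, $\delta$, $\gamma$ are compositions of mutations through homogeneous bundles. So all the constructions of this section take place in the $E_6$-equivariant derived categories.

We say that a complex on $\dP$ has \emph{amplitude} in $[a,b]$ if it is locally isomorphic to a complex of free modules of finite rank placed in degrees $a,\ldots,b$. This property is stable under extensions.

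\begin{prop}\label{resolution}
The complex $\cR_{ij}$ has a filtration whose successive factors are
\[
\cK_j^{i,0}\ts\sO_{\dP}\qquad\text{and}\qquad Z_j^{i,t}\ts\sO_{\dP}(-t-1),\quad0\le t<\ell_i.
\]
In particular it has amplitude in $[-7,0]$, and $\cR_{02}$, $\cR_{12}$, $\cR_{22}$ are the cones of equivariant maps
\begin{equation}\label{matrices}
W^*\ts\sO_{\dP}(-1)\to W\ts\sO_{\dP},\qquad
V\ts\sO_{\dP}(-2)\xrightarrow{h'}V^*\ts\sO_{\dP},\qquad
\sO_{\dP}(-3)\to\sO_{\dP}.
\end{equation}
\end{prop}

\begin{proof}
We compute $G_j$ by successive approximation. Put $F_0=p^*\cK_j$ and $D_k=\delta\iota_*F_k$. Let $F_{k+1}$ be the cone of the map $\iota^*D_k\to F_k$ adjoint to $D_k\to\iota_*F_k$. Clearly $\gamma F_k\cong G_j$ for all $k$.

For any $K$ on $X\times\dP$ there is a triangle $K\to\iota_*\iota^*K\to K(-1,-1)[1]$. For $K=\cK_j\boxtimes\sO_{\dP}$ it reads
\[
\cK_j\boxtimes\sO_{\dP}\to\iota_*F_0\to K_0,\qquad K_0=Z_j\boxtimes\sO_{\dP}(-1).
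\]
The octahedral axiom, applied to $D_k\to\iota_*\iota^*D_k\to\iota_*F_k$, gives a triangle
\[
\alpha\iota_*F_k\to\iota_*F_{k+1}\to K_{k+1},\qquad K_{k+1}=D_k(-1,-1)[2].
\]
In these triangles the first term is killed by $\delta$. Hence $D_k=\delta K_k$, and $\alpha\iota_*F_k$ has a filtration with factors $\cK_j\boxtimes\sO_{\dP},\ \alpha K_0,\ldots,\alpha K_k$.

The passage from $K_k$ to $K_{k+1}=(\delta K_k)(-1,-1)[2]$ deletes the factors $S_{i,0}$. It replaces each remaining $S_{i,t}$ by $S_{i,t-1}$, which is again in the collection, and it preserves their order. By induction, $K_k$ is the external product of $\sO_{\dP}(-k-1)$ with an object whose coefficient of index $(i,t)$ is $Z_j^{i,t+k}$.

In particular $\delta K_{11}=0$. So $F_{11}\in\sC$, and $F_{11}\cong G_j$. We obtain the filtration of $\cR_{ij}$ by taking the coefficient of $S_{i,0}$ in each factor of $\iota_*F_{11}$. The other assertions follow from Proposition~\ref{seven}.
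\end{proof}

\section{Restriction to the complement of the dual Cayley plane}\label{s3}

Set $U=\dP\setminus\check X$. For $y\in\dP$, let $\iota_y:X_y\hookrightarrow X$ be the corresponding hyperplane section.

\begin{lem}\label{fibres}
Let $F\in\Db(X_y)$. Then $F=0$ in each of the following cases:
\begin{enumerate}[i)]
\item $y\notin Y$ and $\iota_{y*}F\in\cA_0$;
\item $y\in U$ and $\iota_{y*}F\in\langle\cS^*,\sO_X\rangle$.
\end{enumerate}
\end{lem}

\begin{proof}
i) It is shown in \cite[Theorem~1.1 and (1.3)]{BKS} that $\Db(X_y)$ is generated by the restrictions of the $\cS_i(t)$ with $1\le t<\ell_i$. These bundles are left orthogonal to $\cA_0^*$ on $X$. By Grothendieck duality, $\iota_{y*}(F^*(1))\cong(\iota_{y*}F)^*[1]$ lies in $\cA_0^*$. Thus $F^*(1)=0$.

ii) We begin with an argument of Samokhin \cite{Sam}, also used in \cite{BKS}. There is a triangle $B^\bullet\ts\sO_X\to\iota_{y*}F\to A^\bullet\ts\cS^*$. The cohomology sheaves of $\iota_{y*}F$ are torsion, so the long exact sequence breaks into short ones
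\[
0\to A\ts\cS^*\xrightarrow{\phi}B\ts\sO_X\to\iota_{y*}\cH^n(F)\to0,
\]
with $\dim B=10\dim A$. We must show that $A=0$.

The cokernel of $\phi$ is killed by $y\in H^0(\sO_X(1))$. Hence there is a map $\psi:B\ts\sO_X\to A\ts\cS^*(1)\cong A\ts\cS$ such that $\psi\phi$ is multiplication by $y$. Since $H^0(\cS)=V$, the maps $\phi$ and $\psi$ are induced by linear maps
\[
f:A\ts V^*\to B,\qquad g:B\to A\ts V.
\]
By Lemma~\ref{bott}, $\Hom(V^*,V)\to\Hom(\cS^*,\cS)$ is an isomorphism, and these spaces contain the representation $V^*$ exactly once. On the left this copy consists of the $h_y$, and on the right of the multiplications by $y$. So $gf$ is a nonzero multiple of $\mathrm{id}_A\ts h_y$. For $y\in U$ the rank of $h_y$ is at least $18$. Therefore $18\dim A\le\dim B=10\dim A$, and $A=0$.
\end{proof}

The map $\pi$ is flat, so we can apply this lemma to the restrictions of an object of $\sC$ to the fibres. By i), all objects of $\sC$ vanish over $\dP\setminus Y$. By ii) and \eqref{factors}, an object $F$ of $\sC$, defined over an open subset of $U$, vanishes as soon as $\bH(G_2,F)=0$.

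\begin{lem}\label{column}
We have $\cR_{22}=\sO_Y$. The complexes $\cR_{02}$ and $\cR_{12}$ are arithmetically Cohen--Macaulay sheaves on $Y$, of ranks $126$ and $18$. After rescaling, $hh'=h'h=c$, and
\[
\cR_{12}\cong\cN(1)\cong\cN^\vee,\qquad\cM^\vee\cong\cM(-2),
\]
where ${}^\vee$ denotes $\sHom(-,\sO_Y)$. Locally on $Y$, each of $\cM$ and $\cN$ has $\sO_Y$ as a direct summand.
\end{lem}

\begin{proof}
The square matrices \eqref{matrices} are invertible outside $Y$, so they are injective and the $\cR_{i2}$ are their cokernels. The third matrix is a cubic form without zeros outside $Y$, hence a multiple of $c$. Thus $\cR_{22}=\sO_Y$. As modules over $\cR_{22}$, the sheaves $\cR_{i2}$ are killed by $c$. Their ranks on $Y$ are given by the degrees of the determinants, namely $378/3$ and $54/3$.

Since $c$ kills the cokernel of $h'$, the matrix $c\,h'^{-1}$ is regular. It is equivariant with linear entries, so it is an invariant of $V^{\ts3}$. Such an invariant is unique up to a scalar, and we may assume that $c\,h'^{-1}=h$. So $(h,h')$ is a symmetric matrix factorization of $c$. Its restriction to $Y$ is an exact, self-dual periodic complex, which gives the stated isomorphisms.

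Up to twists, $\cN$ and $\cM$ are the images of $h_{|Y}$ and $h'_{|Y}$. They locally have a free summand provided that $h$ and $h'$ vanish nowhere. It suffices to check this at diagonal matrices, where it is clear for $h$. The $3\times3$ block in \eqref{hessian} has determinant $2c$. The corresponding block of $h'$ is therefore half its adjugate, with diagonal entries $-\xi_i^2/2$.
\end{proof}

\begin{lem}\label{local}
Let $F\in\sC$. Suppose that, over $U$, the complex $\bH(F,G_2)$ is a locally free $\sO_Y$-module placed in degree $0$. Then, locally over $U$, the object $F$ is a direct sum of copies of $G_2$.
\end{lem}

\begin{proof}
We work over an affine neighbourhood of a point of $Y\cap U$, which we shrink as needed. We first claim that every object $F'$ of $\sC$ is locally in the triangulated category generated by $G_2$.

Indeed, $\cH^\bullet\bH(G_2,F')$ is a coherent graded $\sO_Y$-module. A choice of generators gives a map $\bigoplus_kG_2[n_k]\to F'$. Passing to its cone replaces this module by a shift of its first syzygy. As $Y\cap U$ is smooth, we reach a free module after finitely many steps. Choosing a basis at the next step, we reach an object killed by $\bH(G_2,-)$. Such an object is zero, and the claim follows.

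A local basis of $\bH(F,G_2)$ defines a map $F\to G_2^{\oplus n}$ whose cone $F'$ satisfies $\bH(F',G_2)=0$. By the claim, $\bH(F',F')=0$. So $F'=0$.
\end{proof}

Cohen--Macaulay sheaves on $Y$ are locally free on the smooth locus. Hence Lemma~\ref{local} applies to $G_0$ and $G_1$.

\section{Proof of the main result}\label{s4}

Write $\Psi F=\bH(G_2,F)$. We first extend the description of Section~\ref{s3} across $\check X$.

\begin{lem}\label{depth}
Let $F,F'\in\sC$ be, locally over $U$, direct sums of copies of $G_2$. Suppose that $\Psi F$, $\Psi F'$ and $\bH(F,F')$ have amplitude in $[-8,0]$. Then they are reflexive sheaves on $Y$, and composition induces an isomorphism
\[
\bH(F,F')\cong\sHom(\Psi F,\Psi F').
\]
\end{lem}

\begin{proof}
Let $K$ be one of the three complexes, and let $\epsilon:U\hookrightarrow\dP$ be the inclusion. The complex $\epsilon^*K$ is a vector bundle on $Y\cap U$. Since $\check X$ has codimension $10$, the local cohomology of $\sO_{\dP}$ along $\check X$ lies in degree $10$. So that of $K$ lies in degrees at least $2$. Consequently $\cH^nK\cong\cH^n(\epsilon_*\epsilon^*K)$ for $n\le0$.

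Thus $K$ is a sheaf, equal to the underived direct image of a vector bundle on the smooth locus of the normal variety $Y$. In particular it is reflexive. The map in the statement is an isomorphism over $U$, because $\cR_{22}=\sO_Y$. Being a map of reflexive sheaves, it is an isomorphism everywhere.
\end{proof}

By Proposition~\ref{resolution}, this applies to all pairs $(G_i,G_j)$. Put $\cN_j=\Psi G_j$. We get isomorphisms, compatible with composition,
\begin{equation}\label{algebra}
\cR_{ij}\cong\sHom(\cN_i,\cN_j)\qquad(0\le i,j\le2).
\end{equation}
In particular $\cN_j\cong\cR_{j2}^\vee$. By Lemma~\ref{column}, $\cN_2=\sO_Y$, $\cN_1\cong\cN$, and $\cN_0$ is arithmetically Cohen--Macaulay of rank $126$.

To obtain $\cM$, note that $\Hom(G_1,G_2)=H^0(\cR_{12})=V^*$, and define $G_3$ by the triangle
\[
G_1\to V\ts G_2\to G_3.
\]

\begin{lem}\label{flop}
We have $\Psi G_3\cong\cM$ and $\bH(G_2\oplus G_3,G_2\oplus G_3)\cong\sEnd(\sO_Y\oplus\cM)$.
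\end{lem}

\begin{proof}
The functor $\bH(-,G_2)$ takes the map $G_1\to V\ts G_2$ to the surjection $V^*\ts\sO_Y\to\cR_{12}$, with kernel $\cM(-2)$. By \eqref{algebra}, $\Psi$ takes it to the dual map, which is the inclusion $\cN\subset V\ts\sO_Y$. So $\bH(G_3,G_2)\cong\cM(-2)$ and $\Psi G_3\cong\cM$. Both have amplitude in $[-1,0]$, and Lemma~\ref{local} applies to $G_3$. By Lemma~\ref{depth}, it remains to bound the amplitude of $\bH(G_3,G_3)$.

We use the triangles
\[
\cR_{11}\to V\ts\cR_{12}\to\bH(G_1,G_3),\qquad
\bH(G_3,G_3)\to V^*\ts\Psi G_3\to\bH(G_1,G_3).
\]
By the first, $\bH(G_1,G_3)$ has amplitude in $[-8,0]$. By the second, $\bH(G_3,G_3)$ has amplitude in $[-7,1]$. The first also shows that $\cH^0\bH(G_1,G_3)$ is a quotient of $V\ts\cR_{12}$, so it is generated by the compositions $G_1\to G_2\to G_3$. Thus the second map of the second triangle is surjective on $\cH^0$. Hence $\cH^1\bH(G_3,G_3)=0$, and the amplitude is in $[-7,0]$.
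\end{proof}

\begin{proof}[Proof of parts i) and ii) of the Theorem]
Take $G=G_3$ if $\cR=\sEnd(\cM)$, and $G=G_1$ if $\cR=\sEnd(\cN)$. In both cases $\bH(G,G)=\cR$. By \eqref{algebra} and Lemmas~\ref{flop} and~\ref{column}, the object $G_2$ is a direct summand of $G$ locally over $\dP$.

Let $\widehat\sC\subset\Dqc(\cX)$ be the right orthogonal of $\iota^*\sD$. Suppose that $F\in\widehat\sC$ and $\bH(G,F)=0$. Then $\bH(G_2,F)=0$, and therefore $\bH(G_1,F)=0$. By \eqref{factors}, $\iota_*F\cong\sO_X\boxtimes\bH(G_0,F)$. This object vanishes on the complement of $\cX$, which is faithfully flat over $\dP$. So $F=0$.

Thus $G$ is a compact generator of $\widehat\sC$ relative to $\dP$. By Morita theory (\cite{Kel} over an affine base, \cite[\S4.8.5]{Lur} in general), the functor $\bH(G,-)$ is a $\dP$-linear equivalence
\[
\widehat\sC\cong\Dqc(Y,\cR).
\]
On compact objects it gives $\sC\cong\Perf(Y,\cR)$. Its inverse is the Fourier--Mukai functor with kernel $G$, regarded as an $\cR$-module.

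Let $N$ be a coherent $\cR$-module and $F\in\widehat\sC$ the corresponding object. The $G_i$ correspond to perfect complexes. Hence the $\bH(G_i,F)$ have coherent cohomology, in a bounded range of degrees independent of $N$. By \eqref{factors} the same holds for $F$. So $F\in\sC$, and $N$ is perfect. Since $\cX$ is smooth, the sheaves $\mathcal{E}xt^n_\cR(N,N')=\cH^n\bH(F,F')$ vanish for $n$ larger than a constant independent of $N$ and $N'$. This proves i), and gives $\sC\cong\Db(Y,\cR)$.

Finally, Grothendieck duality shows that $F\mapsto F^*\ts p^*\sO_X(1)$ is an anti-equivalence between $\sC$ and the analogous category $\sC'$ defined by $\cA_0^*$. It follows that $\sC'$ is $\dP$-linearly equivalent to $\Db(Y,\cR^{\mathrm{op}})$. As $\cM$ and $\cN$ are self-dual up to twist, $\cR^{\mathrm{op}}\cong\cR$. This completes ii).
\end{proof}

\begin{proof}[Proof of part iii)]
For $G=G_1$, the equivalence takes $G_j$ to $\cR_{1j}=\cP_j$. This module is perfect, and $\mathcal{E}xt^n_\cR(\cP_j,\cR)=\cH^n\cR_{j1}=0$ for $n>0$. So it is locally projective.

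Let $\mathfrak a_s$ be the right orthogonal of $\cA_{s+1}$ in $\cA_s$, where $\cA_{12}=0$. Let $\mathfrak a'_s$ be the projection of $\mathfrak a_s(s+1)$ to $\cA_0$ in \eqref{FM}. The general theory (\cite[\S5 and Theorem~6.3]{Kuz}, \cite[\S\S7--8]{Per}) states that the $\mathfrak a'_s$ generate $\cA_0$, that $\gamma p^*$ is fully faithful on $\cA_0$, and that
\[
\sC=\langle\ldots,\cB_1(-1),\cB_0\rangle,\qquad
\cB_k=\gamma p^*\langle\mathfrak a'_s\mid s\le\dim V-2-k\rangle.
\]
Here only $\mathfrak a_2=\langle\cS_2^*\rangle$ and $\mathfrak a_{11}$ are nonzero, and $\mathfrak a'_2=\langle\cK_2\rangle$ by \eqref{right}. This gives the stated blocks.

For $k\ge0$ we have $\Ext^n(\cP_i,\cP_j(k))=H^n(\dP,\cR_{ij}(k))$. By Proposition~\ref{resolution}, the sheaf $\cR_{ij}(k)$ is an iterated extension of objects $\sO_{\dP}(k-s)[e]$ with $s\le12$ and $e\ge0$. These have no cohomology in positive degrees. So the collection is strongly exceptional.
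\end{proof}

\begin{proof}[Proof of Corollary~\ref{sections}]
The two decompositions follow from the Theorem and the main theorem of homological projective duality \cite[Theorem~6.3]{Kuz}. We use it in the form of \cite[Theorem~8.7]{Per}, which applies to every $L$ once intersections are derived.

Suppose that $Y_L$ is a smooth cubic hypersurface. Then $\PP L$ does not meet $\check X$, so $r\le10$. If $\PP L^\perp$ were not transverse to $X$ at a point $x$, some hyperplane $y\in\PP L$ would be tangent to $X$ at $x$. Then $y$ would be a smooth point of $Y$. By biduality its tangent hyperplane would be $x^\perp\supset\PP L$, and $Y_L$ would be singular at $y$. Hence $X_L$ is smooth of dimension $16-r$.

The algebra $\cR_L$ is the endomorphism algebra of the vector bundle $\cN_{|Y_L}$. The Morita equivalence $\Perf(\PP L,\cR_L)\cong\Db(Y_L)$ takes $\cP_2$ to $\sO_{Y_L}$. Since $27-r\ge15$, the second decomposition becomes
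\[
\Db(Y_L)=\langle\sO_{Y_L}(3-r),\ldots,\sO_{Y_L}(-1),\sC_L\rangle,
\]
with no line bundles when $r\le3$. For $r\ge4$, Serre duality with $\om_{Y_L}=\sO_{Y_L}(3-r)$ identifies $\sC_L$ with $\langle\sO_{Y_L},\ldots,\sO_{Y_L}(r-4)\rangle^\perp$.
\end{proof}

\end{document}
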